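# Superpolynomial Queues for Longest-in-System and All Deterministic Non-Predictive Routing Protocols

Claude

*Autonomous unpublished manuscript*

## Abstract

Longest-in-System (LIS) forwards the oldest waiting packet on every edge. In adversarial queueing theory it is stable on every network at every injection rate $\rho<1$, and it has been a long-standing question whether its queues are polynomial in the size of the network. We show that they are not. On networks with $m\ge 1600/\rho$ edges, the worst-case queue of LIS is $(1-\rho)^{-\Theta(m)}$ for fixed burstiness, uniformly in $\rho$. The lower bound holds with simple routes, bounded degrees, and at most one injection per step in the entire network. We also show that no other deterministic protocol is polynomial unless it looks far ahead along the routes. A protocol that sees only the next $\Lambda$ edges of each route can be forced to hold $2^{\Omega(\sqrt{n/\Lambda})}$ packets on a network with $n$ vertices, at any fixed positive rate. This holds even if the protocol is centralized, remembers the whole past, and may leave edges idle. Both constructions run cycles and quotas, resembling those of freeway ramp metering, on behalf of the adversary at many time scales at once.

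## 1 Introduction

When several packets wait for the same edge of a network, a protocol must decide which one goes first. Adversarial queueing theory (Borodin et al., 2001) evaluates protocols against an adversary that chooses injection times and routes, subject only to a limit on the load of each edge. A protocol is *universally stable* if its queues remain bounded on every network at every rate below capacity. Such a bound may still be exponential in the size of the network. This paper asks which protocols have polynomial bounds.

Andrews et al. (2001) proved that Farthest-to-Go, Nearest-to-Source, Shortest-in-System and Longest-in-System (LIS) are universally stable. They showed that the first three can have exponential queues, and they gave a randomized protocol with polynomial bounds. For LIS they proved only an exponential upper bound, and left open whether a polynomial one holds.

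Later work singled out LIS as the natural candidate. Adler and Rosén (2005) proved that its queues are linear on acyclic networks. Weinard (2005) proved exponential lower bounds for priority rules that do not keep time. First-in-First-out can be unstable at arbitrarily low rates (Bhattacharjee et al., 2005). The closest negative result on LIS is due to Andrews and Zhang (2004), who obtained delays exponential in the route length. Their network is itself exponentially large, so the result does not exclude a bound polynomial in the network size. On the positive side, Andrews et al. (2005) gave a deterministic polynomial protocol that computes deadlines from the complete routes.

To our knowledge, two questions have therefore remained open. Is LIS polynomial? If not, is there some other deterministic polynomial protocol that, like LIS, does not inspect the remaining route? Such protocols are called *non-predictive*. We answer both questions in the negative.

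Our constructions resemble the ramp metering scheme of Pooladsanj, Savla and Ioannou (2022), which builds on the quota policy of Georgiadis et al. (1995). There, on-ramps operate in synchronous *cycles*, and each cycle serves a *quota* of vehicles collected beforehand. The analysis bounds the work in a cycle by what a preceding time window could supply. The authors also observe that a quota tends to leave as a dense platoon. They use these effects to keep queues short.

Our adversaries also group packets into quotas, with cycles of geometrically many lengths running simultaneously. The bound on quotas then limits the total progress that a protocol can make. The platoons let a sparse stream of old packets block an edge completely. We borrow the terminology and, for the platoons, the picture of batched release, and use no theorem of that paper.

Two other ingredients have precedents. Fixing routes only after watching a deterministic protocol appears in the static lower bound for non-predictive strategies of Leighton et al. (1994), and in the rerouting argument of Lotker et al. (2004). Delaying a packet by successive groups of older packets is the mechanism of Andrews and Zhang (2004). The new difficulty is to sustain such delays for exponentially long on a small network, without letting any packet repeat a vertex.

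The contributions are the following.

- We prove that every deterministic protocol with lookahead $\Lambda$ has worst-case backlog and delay $2^{\Omega(\sqrt{n/\Lambda})}$ at every fixed rate (Theorem 1). A polynomial protocol must therefore see $\Omega(n/\log^2 n)$ edges ahead.
- We construct bounded-degree networks with $m$ edges on which LIS builds a queue of $(1-\rho)^{-m/1920}$ packets (Theorem 2).
- Comparing this with the known upper bound, we determine the logarithm of the worst-case queue of LIS up to an absolute constant factor, jointly in the size, the rate and the burstiness (Corollary 1).

Section 2 lists the notation and Section 3 describes the model. Section 4 presents the two adversaries and the results, and Section 5 concludes. The proofs are in the appendices.

## 2 Notations

| Notation | Description |
|---|---|
| *Network and demand* | |
| $n$, $m$ | Numbers of vertices and edges |
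| $\rho$, $b$ | Rate and burstiness |
| $a_r=\lceil r/\rho\rceil$ | Injection step of packet $r$ in a thin demand |
| *Protocols* | |
| $\Lambda$ | Lookahead |
| $Q_{\rm LIS}(m,\rho,b)$ | Worst-case queue of LIS |
| *Nested-cycle adversary* | |
| $J$, $T=2^J$ | Number of levels and time horizon |
| $P$, $H$ | Numbers of meters in the network and on a route |
| $\nu(u)$ | Largest $\nu$ such that $2^\nu$ divides $u$ |
| *Platoon adversary* | |
| $(j,u)$ | Cycle with level $j$ and position $u$ |
| $J$, $B$, $2A$ | Top level, ratio between levels, and meters per level |
| $L(r)$, $\kappa r$ | Lowest and highest positions available to packet $r$ |

**Table 1.** Main notation.

## 3 Problem Formulation

### 3.1 Network and Demand Model

A network is a directed graph without loops or parallel edges. Each edge has an unbounded queue. Each packet has a *route*, which is a directed path without repeated vertices, fixed when the packet is injected.

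Time proceeds in integer steps. In step $t$, newly injected packets first join the queue of their first edge. Each edge then sends at most one packet from its queue. That packet is available at its next edge in step $t+1$, or is delivered at time $t+1$ if its route has ended. Its *delay* is the delivery time minus the injection step. Queue sizes are measured just before sending.

Let $0<\rho<1$ and $b\ge1$. A demand is *$(\rho,b)$-admissible* if, for every edge and every interval of $\tau$ steps, at most $\rho\tau+b$ of the packets injected in that interval have the edge on their route.

Our lower bounds use a much smaller class of demands. A *thin demand of rate $\rho$* is a finite set of packets with distinct indices $r\in\{0,1,2,\dots\}$, where packet $r$ is injected in step
$$a_r=\lceil r/\rho\rceil .$$
These steps are distinct, and any $\tau$ consecutive steps contain at most $\lceil\rho\tau\rceil$ of them. A thin demand is therefore $(\rho,1)$-admissible whatever its routes are.

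### 3.2 Protocols and Performance

A protocol decides which packet, if any, each edge sends. It is *greedy* if it never leaves an edge with a nonempty queue idle. LIS is the greedy protocol that sends a packet with the earliest injection step. In a thin demand there are no ties, and LIS sends the smallest index. We write $Q_{\rm LIS}(m,\rho,b)$ for the supremum of the queue sizes under LIS, over all networks with at most $m$ edges, all $(\rho,b)$-admissible demands and all ways of breaking ties.

A deterministic protocol has *lookahead $\Lambda$* if its decisions depend only on the following:

- the network, the current time, and all injections and transmissions so far, anywhere in the network;
- the origin, destination and route length of each injected packet;
- the next $\Lambda$ edges of each packet's route, counting the edge at which it waits.

Such a protocol need not be greedy, distributed or efficiently computable. The five deterministic priority rules named in the introduction have lookahead one. So does every rule that computes deadlines from injection times and hop counts.

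### 3.3 Meters, Cycles and Quotas

Both adversaries designate some edges or short paths as *meters*. They organize the use of the meters into *cycles*, and the packets sent through a cycle form its *quota*. Each cycle has a *level*, and cycles of higher level are geometrically longer and rarer. A packet only moves forward, from one cycle to a later one. There are exponentially many cycles but few meters, so each meter is reused many times.

## 4 Adversary Design and Performance Analysis

Section 4.1 treats arbitrary protocols with limited lookahead. Section 4.2 gives a sharper construction for LIS, which is compared with an upper bound in Section 4.3. Section 4.4 discusses protocols that know the complete routes.

### 4.1 Nested-Cycle Adversary

The first adversary simulates the protocol and writes each route one meter at a time. Its aim is to keep the packets concentrated on so few meters that they cannot be delivered as fast as they arrive.

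**Definition 1 (Nested-cycle adversary).** Given $\rho$ and positive integers $\Lambda,J$, let
$$T=2^J,\qquad H=\lceil 4J^2/\rho\rceil,\qquad P=2H+J^2 .$$
In a complete directed graph, select an origin, a destination, and $P$ vertex-disjoint paths of $\Lambda$ edges each that avoid these two vertices. The paths are the meters. The first edge of a meter is its *stop line*.

Every route starts at the origin, traverses $H$ distinct meters and ends at the destination, with a single edge between consecutive parts. The packets are $r=1,\dots,\lfloor\rho(T-1)\rfloor$, and packet $r$ is injected in step $a_r$.

The cycles are numbered $u=1,\dots,T-1$. Cycle $u$ has level $\nu(u)$ and is *open* in steps $u,\dots,u+2^{\nu(u)}-1$. Routes are built as follows.

- **(N1)** At the beginning of step $u$, cycle $u$ receives a set of at most $J$ meters. This set is disjoint from the sets of the other open cycles, and no packet has already been assigned all of its members.
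- **(N2)** A packet *leaves cycle $0$* when it is injected. It *leaves cycle $v\ge1$* when it crosses the stop line of the meter assigned to it in that cycle. Suppose that a packet with fewer than $H$ assigned meters leaves cycle $v$ in step $t\le T-1$. It then joins the quota of the cycle of highest level in $\{v+1,\dots,t\}$. It is assigned a meter of that cycle which it has not been assigned before, and this becomes the next meter on its route.
- **(N3)** After step $T-1$, each route is completed arbitrarily to $H$ distinct meters.

**Example 1.** In step 11 the open cycles are 8, 10 and 11. A packet leaving any of the cycles $0,\dots,7$ joins cycle 8. A packet leaving cycle 8 or 9 joins cycle 10, and one leaving cycle 10 joins cycle 11.

**Theorem 1.** *Let $0<\rho<1$, let $\Lambda,J$ be positive integers with $\rho2^J\ge8$, and let $n\ge24\Lambda J^2/\rho$. Consider any deterministic protocol with lookahead $\Lambda$ on the complete directed graph with $n$ vertices. There is a thin demand of rate $\rho$ under which at least $\rho2^{J-1}$ packets are in the network at the same time, and some packet has delay at least $2^{J-2}$. All routes have the same origin, destination and length.*

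*Proof.* See Appendix B.1. ∎

**Remark 1.** Fix $\rho$ and take $J=\lfloor\sqrt{\rho n/(24\Lambda)}\rfloor$. When $n/\Lambda$ is large, the backlog and the delay are $2^{\Omega(\sqrt{n/\Lambda})}$. Some single queue holds at least a fraction $n^{-2}$ of the backlog. All three quantities are superpolynomial whenever $\Lambda=o(n/\log^2n)$.

### 4.2 Platoon Adversary

Theorem 1 already shows that LIS is not polynomial. To find its true growth rate, we use the fact that its order of service is known in advance. Each cycle will use a single edge and release its quota as an uninterrupted platoon, in order of index. Younger members arrive early and wait behind older ones. The oldest members arrive exactly on time, from a cycle one level below or, at the lowest level, from the preceding cycle.

Set $\kappa=(1-\rho)/(2\rho)$ and
$$(B,A)=\begin{cases}(\lfloor1/\kappa\rfloor,\;6),&\rho\ge2/3,\\ (4,\;\max\{6,\lceil20\kappa\rceil\}),&\rho<2/3.\end{cases}$$
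Appendix A verifies that
$$B\ge4,\quad 6\le A\le 10/\rho,\quad A\ge5\kappa B,\quad \min\{B,2A\}\le12,\quad B\ge(1-\rho)^{-A/12}.\tag{1}$$
Let $\ell_0=0$ and $\ell_j=AB^{j-1}$ for $j\ge1$. Let $L(r)=\lceil(a_r-r)/4\rceil$. Since $1/\rho=1+2\kappa$, the function $L$ is nondecreasing and satisfies
$$0\le L(r)<\kappa r/2+1 .\tag{2}$$

**Definition 2 (Platoon adversary).** Fix an integer $J\ge2$. A cycle is a pair $(j,u)$, where $j\ge0$ is its level and the position $u$ is an integer multiple of $B^j$. For such a cycle, $u^-$ denotes the largest multiple of $B^{j+1}$ that is strictly less than $u$.

- **(P1) Meters.** The meters are vertex-disjoint edges $e(j,i)$, for $0\le j\le J$ and $i\in\mathbb Z_{2A}$. Cycle $(j,u)$ runs on the meter $e(j,\,u/B^j\bmod 2A)$. Each meter has its own *on-ramp*, a path of three edges that ends at the tail of the meter.
- **(P2) Links.** For every cycle $(j,u)$ with $j\le J$, a *link* leads to its meter from the meter of each of the cycles
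$$(j-1,u),\qquad(j,u-B^j),\qquad(j+1,u^-)$$
whose level is in $\{0,\dots,J\}$. A link is a path from the head of one meter to the tail of another, and each ordered pair of meters has at most one link. A link between two meters of level $0$ has three edges and its own interior vertices. Every other link has one edge.
- **(P3) Quotas.** Consider the indices $r\ge0$ with $\kappa r<AB^J$. The *extended itinerary* of $r$ is the list of all cycles $(j,u)$ such that
$$\ell_j\le\kappa r-u<2AB^j,\tag{3}$$
sorted by $u$, with ties sorted by $j$. The *itinerary* of $r$ is the final part of this list in which $u\ge L(r)$. The quota of a cycle consists of the indices whose itinerary contains it.
- **(P4) Routes.** If its itinerary is nonempty, packet $r$ is injected in step $a_r$. It traverses the last $r+4L(r)-a_r\in\{0,1,2,3\}$ edges of the on-ramp of its first meter. It then traverses the meters of its itinerary in order, using the links between them.

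**Theorem 2.** *Let $0<\rho<1$ and $m\ge1600/\rho$. There are a network with at most $m$ edges, with all in-degrees and out-degrees at most $25$, and a thin demand of rate $\rho$, under which LIS builds a queue of at least*
$$(1-\rho)^{-m/1920}$$
*packets. In particular, some packet has at least this delay.*

*Proof.* See Appendix B.2. ∎

The proof determines the entire execution: packet $r$ crosses the meter of cycle $(j,u)$ in step $r+4u+2j$.

**Example 2.** Let $\rho=1/5$ and $J=3$, so that $\kappa=2$, $B=4$, $A=40$ and $L(r)=r$. The quota of cycle $(1,400)$ is $\{220,\dots,359\}$, and it is released in steps $1822,\dots,1961$. Its members arrive as follows.

| Packets | Preceding cycle | Wait | First arrival |
|---|---|---|---|
| 220–239 | $(0,400)$ | 0 | step 1822 |
| 240–357 | $(1,396)$ | 14 | step 1828 |
| 358–359 | $(2,384)$ | 60 | step 1900 |

No packet arrives before the platoon starts, and none arrives after its turn.

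**Remark 2.** Reusing the meters modulo $2A$ creates directed cycles in the network. This is unavoidable, by the linear bound of Adler and Rosén (2005) for acyclic networks.

**Remark 3.** Suppose that a greedy protocol always prefers a packet that is older by more than $\Delta$ steps, where $\Delta$ is a positive integer. On thin demands of rate at most $1/(\Delta+1)$ it coincides with LIS. For fixed $\rho$ and large $m/\Delta$, Theorem 2 therefore gives it queues of size $2^{\Omega(m/\Delta)}$, even if it knows all the routes.

### 4.3 An Outer-Estimate

The following upper bound is essentially that of Andrews et al. (2001). We include a proof to match our timing conventions.

**Proposition 1.** *Under LIS and a $(\rho,b)$-admissible demand on a network with $m$ edges, every delay is at most $(b/\rho)\big((1-\rho)^{-m}-1\big)$, and every queue is at most $b(1-\rho)^{-m}$.*

*Proof.* See Appendix B.3. ∎

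Injecting $\lfloor b\rfloor$ packets on one edge shows that $Q_{\rm LIS}\ge\lfloor b\rfloor$. Together with Theorem 2 and Proposition 1, this gives the following.

**Corollary 1.** *For all $0<\rho<1$, $b\ge1$ and $m\ge1600/\rho$,*
$$\ln Q_{\rm LIS}(m,\rho,b)=\Theta\Big(\ln b+m\ln\frac1{1-\rho}\Big),$$
*with absolute implied constants. For fixed $b$ and a rate $\rho=\rho(m)$, the worst-case queue of LIS is polynomial in $m$ if and only if $\rho=O((\log m)/m)$.*

### 4.4 Discussion of Full Route Information

The restriction on lookahead in Theorem 1 cannot be removed, as the following standard argument shows. Leighton et al. (1994) proved that there is an absolute constant $c_0$ with this property: packets with simple routes of length at most $d$, at most $C$ of which use any one edge, can be delivered in $c_0(C+d)$ steps.

Suppose that $\rho\le1/(2c_0)$. Run fixed cycles of length $\tau=\lceil2c_0(n+b)\rceil$, and take as the quota of each cycle the packets injected in the preceding one. The quota can be delivered in $c_0(\rho\tau+b+n)\le\tau$ steps, so every delay is at most $2\tau$. This protocol is deterministic and has lookahead $n$. At such rates, the lookahead needed for polynomial bounds thus lies between $\Omega(n/\log^2n)$ and $n$.

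## 5 Conclusion and Future Work

We used cycles and quotas at many time scales to force large queues on small networks. The worst-case queue of LIS is $(1-\rho)^{-\Theta(m)}$ for fixed burstiness, so the classical upper bound is tight up to the constant in the exponent. No deterministic non-predictive protocol is polynomial at any fixed positive rate. A polynomial guarantee requires either randomization or information about a large part of each route.

Two questions remain. We do not know whether the exponent $\sqrt n$ in Theorem 1 can be raised to $n$ for all protocols with lookahead one. Our results also do not cover every deterministic protocol that reads complete routes but decides from the contents of a single queue.

## Appendix A. Network Specifications

**Verification of (1).** If $\rho\ge2/3$, then $\kappa\le1/4$. Hence $B\ge4$, $5\kappa B\le5<A$ and $2A=12$. Moreover,
$$B>\frac{2\rho}{1-\rho}-1\ge\frac1{1-\rho}\ge(1-\rho)^{-A/12}.$$

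If $\rho<2/3$, then $B=4$ and $A\ge20\kappa=5\kappa B$. Since $20\kappa=10/\rho-10$, we have $A\le10/\rho$. Convexity gives $\ln\frac1{1-\rho}\le\frac32\rho\ln3$, and therefore
$$\frac A{12}\ln\frac1{1-\rho}\le\frac54\ln3<\ln4 .$$
The remaining inequalities are immediate.

**Size of the network in Definition 2.** Write $i=u/B^j$. Links into the meter of $(j,u)$ come from
$$e(j-1,\,iB),\qquad e(j,\,i-1),\qquad e(j+1,\,\lceil i/B\rceil-1),$$
with second arguments modulo $2A$. The first two are determined by $i\bmod2A$. For fixed $i\bmod 2A$, the third takes at most $\min\{B,2A\}\le12$ values. Each meter, with its on-ramp and incoming links, thus accounts for at most $1+3+1+3+12=20$ edges. The network has at most $40A(J+1)$ edges, and its in-degrees are at most $15$.

A meter has one outgoing link to its own level. It has at most $\gcd(B,2A)\le12$ links to the level above, and at most $\min\{B,2A\}\le12$ links to the level below. The out-degrees are therefore at most $25$.

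## Appendix B. Proofs of the Main Results

In the first two proofs we give the main argument first and establish the intermediate claims afterwards.

### B.1 Proof of Theorem 1

We have $P\le11J^2/\rho$. Definition 1 uses $P(\Lambda+1)+2\le24\Lambda J^2/\rho$ vertices, so it fits in the network. We show below that (N1) and (N2) can always be carried out, and that the quota $\mathcal Q(u)$ of every cycle satisfies
$$|\mathcal Q(u)|\le J\,2^{\nu(u)+1}.\tag{4}$$

We first check that the simulation is legitimate. Until a packet crosses the stop line of its most recently assigned meter, its next $\Lambda$ edges extend no further than the end of that meter. When it crosses the stop line, its next meter or its final edge is fixed. The origin, destination and route length are the same for all packets. All information available to the protocol in steps up to $T-1$ is therefore fixed before the protocol uses it. Since the protocol is deterministic, injecting the packets with their completed routes reproduces the simulated execution. The routes are simple because their meters are distinct, and the demand is thin.

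For each $\nu\in\{0,\dots,J-1\}$ there are $2^{J-\nu-1}$ cycles of level $\nu$. By (4), the total number of meter assignments up to step $T-1$ is at most
$$\sum_{\nu=0}^{J-1}2^{J-\nu-1}\cdot J2^{\nu+1}=J^2T .$$
A packet needs $H$ assignments before it can be delivered. Hence at most $J^2T/H\le\rho T/4$ packets are delivered by time $T$. Since $\rho T\ge 8$, the number injected is
$$\lfloor\rho(T-1)\rfloor>\rho T-2\ge3\rho T/4 .$$
At least $\rho T/2$ packets thus remain at time $T$.

Suppose that the oldest of them was injected in step $T-\tau$. Then $\rho\tau+1\ge\rho T/2$, so its delay is at least $\tau\ge T/2-1/\rho\ge T/4$. ∎

**Feasibility of (N1).** At most one cycle of each level is open at any time. When cycle $u$ opens, the other open cycles therefore hold at most $J(J-1)$ meters, and at least $2H$ meters are free. Draw $J$ free meters independently and uniformly. A given packet has been assigned at most $H$ meters, so all the draws lie among them with probability at most $2^{-J}$. There are fewer than $2^J$ packets. By the union bound, some outcome satisfies (N1).

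**Feasibility of (N2).** A packet joins a cycle $v\ge1$ no earlier than step $v$, and leaves it in a strictly later step. Injections occur in steps $t\ge1$. Hence $\{v+1,\dots,t\}$ is nonempty whenever (N2) is applied.

This interval has a unique member $u$ of highest level, because between two integers of the same level lies one of higher level. The integer $u+2^{\nu(u)}$ has higher level than $u$, so it exceeds $t$. Thus $u$ is open in step $t$.

When $u$ opened, its set contained a meter not yet assigned to the packet. This also holds if the packet was injected later. Since then, the packet has been assigned only meters of other cycles that were open at the same time as $u$. Their sets are disjoint from that of $u$, by (N1). So the required meter is still available.

**Proof of (4).** Let $\nu=\nu(u)$ and $v_0=u-2^\nu$. Then $v_0$ is a multiple of $2^{\nu+1}$, and every cycle in $\{v_0+1,\dots,u\}$ has level at most $\nu$.

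Take a packet in $\mathcal Q(u)$. The cycles that it visits form an increasing sequence starting at $0$. Let $v'$ be the first of them that exceeds $v_0$, let $v\le v_0$ be the preceding one, and let $t'$ be the step in which the packet moved from $v$ to $v'$. Then $v_0<v'\le u$ and $t'\ge v'$. If $v<v_0$, then $v_0$ belongs to $\{v+1,\dots,t'\}$ and has higher level than $v'$, contrary to (N2). Hence $v=v_0$.

The packet joins $u$ while $u$ is open, so
$$v_0<t'<u+2^\nu=v_0+2^{\nu+1}.$$
Thus every member of $\mathcal Q(u)$ leaves cycle $v_0$ within a window of fewer than $2^{\nu+1}$ steps. At most $J$ packets leave $v_0$ in one step: it has at most $J$ stop lines if $v_0\ge1$, and at most one packet is injected per step if $v_0=0$. This proves (4).

### B.2 Proof of Theorem 2

Let $x=m/(40A)$. By (1), $x\ge4$. Use Definition 2 with $J=\lfloor x\rfloor-1\ge3$. Appendix A gives the bounds on the number of edges and on the degrees.

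*The routes are well defined.* A cycle in an itinerary has $u\ge0$. Hence $\ell_j\le\kappa r<AB^J$, and so $j\le J$.

Let $(j,u)$ belong to the extended itinerary of $r$, and put $y=\kappa r-u$. We show below that its predecessor in that list is given by
$$\begin{array}{lll}
\text{(i)}& j\ge1\text{ and }y<2AB^{j-1}: &(j-1,u);\\[2pt]
\text{(ii)}&\text{not (i), and }y<(2A-1)B^j: &(j,u-B^j)\text{ or }(j+1,u-B^j);\\[2pt]
\text{(iii)}& y\ge(2A-1)B^j: &(j+1,u^-).
\end{array}\tag{5}$$
If the second alternative in (ii) occurs, then $u-B^j=u^-$. So (P2) provides every link that is needed.

By (3), two positions of level $j$ in one itinerary differ by less than $2AB^j$. These cycles therefore run on different meters, and every route is simple.

*The timetable.* Put $h(j,u)=4u+2j$. Consider the timetable in which packets never wait on on-ramps or links, and packet $r$ crosses the meter of each cycle $(j,u)$ of its itinerary in step $r+h(j,u)$. Let $w$ be this step minus the step in which the packet becomes available at that meter.

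Packet $r$ becomes available at its first meter in step $r+4L(r)$. Counting link lengths gives
$$w=\begin{cases}
4(u-L(r))+2j,&\text{if }(j,u)\text{ is its first cycle},\\
0,&\text{if it comes from }(j-1,u),\\
0,&\text{if }j=0\text{ and it comes from }(0,u-1),\\
4B^j-2,&\text{if }j\ge1\text{ and it comes from }(j,u-B^j),\\
4(u-u^-)-4,&\text{if it comes from }(j+1,u^-).
\end{cases}\tag{6}$$

Let $r_0=\lceil(u+\ell_j)/\kappa\rceil$. The lower bound in (3) says that $r\ge r_0$. The other conditions for membership in the quota remain true when $r$ is decreased. A nonempty quota is therefore an interval $\{r_0,\dots,r_1\}$. We show below that each of its members satisfies
$$0\le w\le r-r_0 .\tag{7}$$

*The timetable is the execution of LIS.* No two packets compete for an on-ramp edge, because the steps $r+4L(r)$ are distinct.

Now consider a cycle with quota $\{r_0,\dots,r_1\}$, and write $h=h(j,u)$. By (7), no member reaches the meter before step $r_0+h$, and member $r$ has reached it by step $r+h$. The members are thus at the meter only during the window $[r_0+h,\,r_1+h]$. In step $r+h$ of this window, the oldest member present is $r$.

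A later cycle $(j,u')$ on the same meter has $u'\ge u+2AB^j$. By (3), all its members have indices greater than $r_1$. Also $h(j,u')>h$. Its window therefore begins after the present window ends.

Hence, in the timetable, every meter with a nonempty queue sends exactly its oldest packet. A link is fed by a single meter, so no two packets compete for a link edge. By induction on time, LIS follows the timetable.

*A long queue.* Take $j=J-1$ and $u=2AB^j$. Consider the indices $r$ with
$$3AB^j\le\kappa r<(4A-3)B^j .$$
They satisfy $\kappa r<AB^J$ because $B\ge4$. They also satisfy $AB^j\le y<(2A-3)B^j$. So $(j,u)$ is in their extended itineraries, and case (ii) of (5) applies. By (2),
$$L(r)<(2A-\tfrac32)B^j+1\le u-B^j .$$
Hence both $(j,u)$ and its predecessor belong to their itineraries. By (6), each of these packets waits at least $4B^j-4\ge3B^j$ steps at the meter of $(j,u)$.

These indices are consecutive. By (1), their number is at least
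$$\frac{(A-3)B^j}\kappa-1\ge\frac52B^{j+1}-1\ge3B^j .$$
In the step in which the first of them is sent, the first $3B^j$ of them are therefore all in the queue.

Finally, $J-1\ge x-3\ge x/4$, so (1) gives
$$B^{J-1}\ge(1-\rho)^{-Ax/48}=(1-\rho)^{-m/1920}.\qquad∎$$

**Proof of (5).** In case (i), the cycle $(j-1,u)$ satisfies (3), since $\ell_{j-1}\le\ell_j\le y<2AB^{j-1}$. It immediately precedes $(j,u)$ in the sorting order.

Suppose now that (i) fails. Let $(i,v)$ be an earlier cycle in the extended itinerary, so that $\kappa r-v\ge y$. If $j\ge1$, then $y\ge2AB^{j-1}$, and (3) forces $i\ge j$. If $j=0$, the same conclusion is trivial. Consequently $v<u$.

If moreover $v\ge u-B^{j+1}$, then
$$\kappa r-v<2AB^j+B^{j+1}\le AB^{j+1}=\ell_{j+2},\tag{8}$$
where we used $B\ge4$ and $A\ge2$. So $i\in\{j,j+1\}$ for all such cycles.

In case (ii), the cycle $(j,u-B^j)$ satisfies (3), and no multiple of $B^j$ lies strictly between $u-B^j$ and $u$. The predecessor therefore has position $u-B^j$ and level $j$ or $j+1$.

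In case (iii), no earlier cycle of level $j$ satisfies (3), because $y+B^j\ge2AB^j$. The cycle $(j+1,u^-)$ does satisfy (3): we have $\kappa r-u^->y\ge AB^j=\ell_{j+1}$, and the upper bound follows from the inequalities in (8) with $v=u^-$. It is the latest earlier cycle of level $j+1$, so it is the predecessor.

**Proof of (7).** Every value in (6) is nonnegative. For the upper bound, note that $r-r_0>(y-\ell_j)/\kappa-1$. Since $w$ and $r-r_0$ are integers, it suffices to show that
$$\kappa w\le y-\ell_j .$$
We follow the cases of (5). If $(j,u)$ is the first cycle of the itinerary, then its predecessor in the extended itinerary has position less than $L(r)$.

- In case (i), the predecessor has the same position $u$, so it belongs to the itinerary. Hence $w=0$.
- In case (ii) with $j=0$, either the packet comes from $(0,u-1)$ or $(1,u-1)$, or this is its first cycle and $u=L(r)$. In each case (6) gives $w=0$.
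- In case (ii) with $j\ge1$, (6) gives $w\le4B^j+2j\le5B^j$. On the other hand, $y-\ell_j\ge AB^{j-1}\ge5\kappa B^j$ by (1).
- In case (iii), (6) gives $w\le4B^{j+1}+2j\le5B^{j+1}$. On the other hand, $y-\ell_j\ge(2A-1-A/4)B^j\ge AB^j\ge5\kappa B^{j+1}$ by (1).

### B.3 Proof of Proposition 1

Consider the finitely many packets injected up to some fixed step. Later packets never take priority over them, so all of them are delivered. Let $W$ be their largest delay, attained by a packet injected in step $a$ whose route has $k\le m$ edges. For $0\le i<k$, let $a+x_i$ be the step in which this packet becomes available at its $(i+1)$-th edge. Put $x_k=W$, and note that $x_0=0$.

In each of the steps $a+x_i,\dots,a+x_{i+1}-1$, that edge sends a packet injected no later than step $a$. Each such packet is delivered at time $a+x_i+1$ or later, so it was injected no earlier than step $a+x_i+1-W$. Admissibility gives
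$$x_{i+1}-x_i\le\rho(W-x_i)+b .$$
Equivalently, $W-x_{i+1}\ge(1-\rho)(W-x_i)-b$. Iterating,
$$0\ge(1-\rho)^kW-\frac b\rho\big(1-(1-\rho)^k\big),$$
which proves the delay bound.

The packets in a queue at that fixed step were injected during the last $W$ steps, and all of them use the same edge. Their number is at most $\rho W+b\le b(1-\rho)^{-m}$. ∎
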